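\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dev}{dev}

\begin{document}
\numberwithin{equation}{section}

\title[Critical exponents and the topology of OC manifolds]{Critical exponents of discrete subgroups of ${\rm F}_{4(-20)}$ and the topology of octonionic contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A torsion-free discrete subgroup $\Gamma$ of ${\rm F}_{4(-20)}$ without parabolic elements satisfies $\delta(\Gamma)\geq\frac32\cd\Gamma-2$, where $\delta$ is the critical exponent and $\cd$ is the cohomological dimension. A convex cocompact group gives equality exactly when it acts cocompactly on a totally geodesic real, complex, quaternionic or octonionic hyperbolic plane. We also prove that a compact subset of topological dimension $k$ of the octonionic Heisenberg group has Hausdorff dimension at least $(3k-1)/2$. This solves Gromov's dimension comparison problem in this group for $k=3$ and $k=7$. As an application, a compact octonionic contact (OC) manifold of nonnegative scalar curvature has a $7$-connected universal cover, unless it belongs to one locally homogeneous family. A scalar positive OC manifold with torsion-free fundamental group $\pi$ is determined up to diffeomorphism by $\pi$ and a torsion class in $H^4(\pi;\mathbb Z)$. The inequalities and the connectivity theorem are proved for ${\rm Sp}(n,1)$ as well.
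\end{abstract}
\keywords{octonionic contact manifolds; discrete subgroups of ${\rm F}_{4(-20)}$; critical exponent; cohomological dimension; the octonionic Heisenberg group; the OC Yamabe operator}
\maketitle

\section{Introduction}

Octonionic contact (OC) and quaternionic contact (qc) manifolds go back to Biquard \cite{Bi}. An OC manifold has dimension $15$ and is locally modelled on the sphere at infinity of the octonionic hyperbolic plane, with transition maps in ${\rm F}_{4(-20)}$. Shi and Wang \cite{SW2} constructed the OC Yamabe operator and divided compact OC manifolds into scalar positive, vanishing and negative ones. For the manifold at infinity of a convex cocompact group $\Gamma$, they showed that the three cases correspond to $\delta(\Gamma)<10$, $\delta(\Gamma)=10$ and $\delta(\Gamma)>10$. In the locally conformally flat case, the corresponding bound on the critical exponent is the source of the topological theorems of Schoen and Yau \cite{SY} (see also \cite{Iz,Na}). In this paper we determine what the number $10$ means for the topology of an OC manifold. This requires a new relation between the critical exponent and dimension.

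We treat both geometries together. Let $X=H^n_{\mathbb F}$, where $\mathbb F=\mathbb H$ and $n\geq2$, or $\mathbb F=\mathbb O$ and $n=2$. The sectional curvature lies in $[-4,-1]$. Let $G={\rm PSp}(n,1)$ or ${\rm F}_{4(-20)}$ be the isometry group, and put
\[
m=\dim_{\mathbb R}\mathbb F,\qquad N=mn,\qquad Q=N+m-2,\qquad \kappa(s)=\frac{n}{n+1}(s+2).
\]
In the octonionic case $N=16$, $Q=22$ and $\kappa(s)=\frac23(s+2)$. Fix $o\in X$. The \emph{critical exponent} $\delta(\Gamma)$ of a discrete subgroup $\Gamma\subset G$ is the infimum of all $s>0$ with $\sum_{\gamma\in\Gamma}e^{-sd(o,\gamma o)}<\infty$. This agrees with the normalization of \cite{SW2}.

\begin{thm}\label{group}
Let $\Gamma$ be a torsion-free discrete subgroup of $G$.

{\rm(1)} Let $i>\kappa(\delta(\Gamma))$ and let $\mathcal V$ be any $\mathbb Z\Gamma$-module. A class in $H^i(\Gamma;\mathcal V)$ which restricts to zero on every parabolic subgroup is zero. In particular, if $\Gamma$ has no parabolic elements, then
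\begin{equation}\label{main}
\cd\Gamma\leq\frac{n}{n+1}\big(\delta(\Gamma)+2\big).
\end{equation}

{\rm(2)} If $\Gamma$ is convex cocompact, equality holds in \eqref{main} if and only if $\Gamma$ acts cocompactly on a totally geodesic subspace congruent to the standard $H^n_{\mathbb F'}\subset X$, where $\mathbb F'\subset\mathbb F$ is one of $\mathbb R,\mathbb C,\mathbb H,\mathbb O$.
\end{thm}

No finite generation is assumed in (1). For ${\rm F}_{4(-20)}$, equality occurs at
\[
(\cd\Gamma,\delta(\Gamma))=(2,1),\quad(4,4),\quad(8,10),\quad(16,22).
\]
Kapovich \cite{Ka} bounded the homological dimension by $\delta+1$ in the real hyperbolic case. See \cite{CP,CFM} for the other spaces of rank one. The best bounds known to us are those of Connell, McReynolds and Wang \cite{CMW}. For subgroups of ${\rm F}_{4(-20)}$ without parabolic elements and with $\delta<4$, $\delta<10$, $\delta<16$, they bound the homological dimension by $4$, $9$, $12$, respectively. Inequality \eqref{main} bounds the cohomological dimension by $3$, $7$, $11$. For ${\rm Sp}(n,1)$ it improves their lower bound on $\delta$ in each dimension strictly between $n$ and $4n$. By Corlette's bound $\delta\leq16$ \cite{Co} and part (2), a torsion-free convex cocompact subgroup of ${\rm F}_{4(-20)}$ is either a lattice or has $\cd\Gamma\leq11$.

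The same inequality holds without any group. Let $S=\partial X$. Denote by $\dim$ the topological dimension and by $\dim_H$ the Hausdorff dimension for the Carnot--Carath\'eodory metric.

\begin{thm}\label{set}
Every nonempty compact set $E\subset S$ satisfies $\dim E+1\leq\kappa(\dim_HE)$. In particular, a compact subset $E$ of the octonionic Heisenberg group satisfies
\[
\dim_HE\geq\frac{3\dim E-1}{2}.
\]
\end{thm}

Gromov \cite{Gr} asked for the least Hausdorff dimension of a compact set of given topological dimension $k$ in a Carnot group. His method uses horizontal submanifolds of complementary dimension. The octonionic Heisenberg group has no horizontal surfaces, so there the method settles the case $k=14$. Comparison with the Euclidean metric \cite{BTW} gives the lower bound $\max(k,2k-8)$. The spheres $\partial H^n_{\mathbb F'}$ give equality in Theorem \ref{set}. Hence the answer is exactly $4$ for $k=3$ and exactly $10$ for $k=7$. In the quaternionic Heisenberg group of dimension $4n-1$, it is exactly $2n$ for $k=2n-1$.

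Since $\kappa\big(\frac{Q-2}{2}\big)=\frac N2$, the threshold for scalar positivity is one of the equality cases of Theorem \ref{group}. This leads to the following result, in which $M$ is not assumed to come from a discrete group.

\begin{thm}\label{top}
Let $M$ be a connected compact OC manifold which is scalar positive or scalar vanishing. Then
\[
\pi_i(M)=0\qquad\text{for }2\leq i\leq7,
\]
unless $M$ is OC equivalent to $(S^{15}\setminus\partial H^2_{\mathbb H})/\Gamma$ for a discrete group $\Gamma$ acting cocompactly on $H^2_{\mathbb H}$. These exceptions are scalar vanishing and have $\pi_7=\mathbb Z$. If $M$ is scalar positive, then $\pi_1(M)$ is word hyperbolic of virtual cohomological dimension at most $7$.

The same holds for spherical qc manifolds of dimension $4n-1\geq7$, with $7$, $S^{15}$, $H^2_{\mathbb H}$ replaced by $2n-1$, $S^{4n-1}$, $H^n_{\mathbb C}$.
\end{thm}

The bound $7$ is less than half of $16$. So we are in the stable range of differential topology, and the fundamental group almost determines the manifold.

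\begin{thm}\label{diff}
A connected compact scalar positive OC manifold with torsion-free fundamental group $\pi$ bounds a compact aspherical $16$-manifold built from handles of index at most $7$. Its diffeomorphism type is determined by $\pi$ and a torsion class in $H^4(\pi;\mathbb Z)$. In particular, each $\pi$ gives finitely many diffeomorphism types, and at most one if $H^4(\pi;\mathbb Z)$ is torsion-free.
\end{thm}

The proofs use the logarithm of a Poincar\'e series, or of the mass of a Patterson--Sullivan density. The use of this function for a gradient flow and for Morse theory is due to \cite{CMW}, and derives from the barycenter method of Besson, Courtois and Gallot \cite{BCG}. In \cite{CMW}, sums of eigenvalues of its Hessian are estimated one boundary point at a time. We instead count the nonpositive eigenvalues after averaging, using an inner product which depends on the measure. This count does not give a volume-decreasing flow, so we replace the flow by a deformation along quasi-geodesics. Both steps are in Section 3. Theorems \ref{set} and \ref{group} are proved in Sections 4 and 5, and Theorems \ref{top} and \ref{diff} in Section 6.

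\section{Preliminaries of hyperbolic spaces, Heisenberg groups and discrete subgroups}

\subsection{Lines in the tangent space}
Each nonzero $v\in T_xX$ lies in a unique $\mathbb F$-line $L(v)$, of real dimension $m$. For $|v|=1$, the Jacobi operator of $v$ has eigenvalue $-4$ on $L(v)\cap v^\perp$ and $-1$ on $L(v)^\perp$ (cf. \cite[\S19]{Mo2}). Let $P_L$ be the orthogonal projection onto a line $L$, and put $\Pi(v)=|v|^2P_{L(v)}$, $\Pi(0)=0$. We identify symmetric forms with symmetric operators.

\begin{lem}\label{lines}
{\rm(1)} Every real linear combination of the projections $P_L$ equals $\sum_{i=1}^na_iP_{L_i}$ for some mutually orthogonal lines $L_1,\dots,L_n$.

{\rm(2)} $\Pi$ is a parallel quadratic map, and $\tr(P_L\Pi(v))=m|P_Lv|^2$.
\end{lem}
\begin{proof}
For $\mathbb H$, (1) is the spectral theorem for quaternionic Hermitian matrices. We have $\Pi(v)=v\otimes v+\sum_{a=1}^3I_av\otimes I_av$, where the $I_a$ are the complex structures. They commute with $P_L$, and (2) follows.

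For $\mathbb O$, there are nine anticommuting symmetric involutions $J_0,\dots,J_8$ of $T_xX$ whose span is parallel. The lines are the $(+1)$-eigenspaces $L_\sigma$ of $J_\sigma=\sum\sigma_aJ_a$, $|\sigma|=1$ (cf. \cite{Fr}). Thus $P_{L_\sigma}=\frac12(I+J_\sigma)$. A linear combination of these has the form $\alpha I+\beta J_\sigma$, which is scalar on $L_\sigma$ and on $L_{-\sigma}$. This gives (1). For a unit vector $v\in L_\tau$,
\[
\langle J_\sigma v,v\rangle=\tfrac12\langle(J_\sigma J_\tau+J_\tau J_\sigma)v,v\rangle=\langle\sigma,\tau\rangle.
\]
Hence $\tr(P_{L_\sigma}P_{L_\tau})=4(1+\langle\sigma,\tau\rangle)=8|P_{L_\sigma}v|^2$. It also follows that $\Pi(v)=\frac12\big(|v|^2I+\sum_a\langle J_av,v\rangle J_a\big)$ for all $v$.
\end{proof}

For $p\in X$ let $b_p=\log\cosh d(\cdot,p)$. For $p\in S$ let $b_p$ be the Busemann function with $b_p(o)=0$. In both cases $v=\nabla b_p$ satisfies $|v|\leq1$ and
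\begin{equation}\label{hessb}
\Hess b_p=I+\Pi(v)-2v\otimes v.
\end{equation}
Indeed, at distance $r$ from $p\in X$ we have $|v|=\tanh r$. The eigenvalues of $\Hess b_p$ are $1-\tanh^2r$ on $v$, $2\tanh r\coth2r=1+\tanh^2r$ on $L(v)\cap v^\perp$, and $1$ on $L(v)^\perp$. The case $p\in S$ is the limit $r\to\infty$.

\subsection{The sphere at infinity and the Heisenberg group}
In the ball model centered at $o$,
\begin{equation}\label{poisson}
e^{-2b_\xi(z)}=\frac{1-|z|^2}{\Psi(z,\xi)},\qquad \Psi(z,\xi)=1-2\langle z,\xi\rangle+|P_{L(\xi)}z|^2,
\end{equation}
for $\xi\in S$, and $\Psi(\cdot,\xi)$ is positive on the closed ball minus $\xi$. Let $K$ be the stabilizer of $o$ and $g_S$ the standard $K$-invariant Carnot--Carath\'eodory metric on $S$. Its distance is comparable to $e^{-(\xi|\eta)_o}$, where $(\xi|\eta)_o$ is the Gromov product. For $\gamma\in G$ we write $\gamma^*g_S=|\gamma'|^2g_S$.

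The Cayley transform identifies $S\setminus\{\infty\}$ conformally with the Heisenberg group $\mathscr H=\mathbb F^{n-1}\oplus{\rm Im}\,\mathbb F$, equipped with its flat metric $g_0$ (cf. \cite{ACD,SW2}). By the Iwasawa decomposition, each element of $G$ is $\tau\circ D_\lambda\circ k$, where $\tau$ is a left translation of $\mathscr H$, $D_\lambda(x,t)=(\lambda x,\lambda^2t)$ and $k\in K$.

We use two standard properties of ${\rm CAT}(-1)$ spaces \cite{BH}. A quasi-geodesic lies within bounded Hausdorff distance of a geodesic, with a bound depending only on its constants. If $p$ and $q$ subtend an angle at least $\theta>0$ at $x$, then
\begin{equation}\label{angle}
d(x,[p,q])\leq C_\theta,\qquad d(p,q)\geq d(p,x)+d(x,q)-C_\theta.
\end{equation}

\subsection{Discrete subgroups}
Let $\Lambda(\Gamma)$ be the limit set of a discrete group $\Gamma$ and $\Omega(\Gamma)=S\setminus\Lambda(\Gamma)$. The latter contains every invariant open set on which $\Gamma$ acts properly. On its compact subsets, $|\gamma'|$ is comparable to $e^{-d(o,\gamma o)}$. The group is \emph{convex cocompact} if $(X\cup\Omega(\Gamma))/\Gamma$ is compact.

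A nonzero finite measure $\mu$ on $S$ is \emph{conformal of dimension $s$} if $\gamma^*\mu=|\gamma'|^s\mu$ for all $\gamma\in\Gamma$. Then $\int e^{-sb_\xi}\,d\mu(\xi)$ is $\Gamma$-invariant. If $\Gamma$ is nonelementary, such a measure exists only for $s\geq\delta(\Gamma)>0$, and there is one of dimension $\delta(\Gamma)$ with support $\Lambda(\Gamma)$, the Patterson--Sullivan measure. If $\Gamma$ is also convex cocompact, its Poincar\'e series diverges at $\delta(\Gamma)$ \cite{Coo,Co}.

Let $\Gamma$ be torsion-free, and fix $\varepsilon_0>0$ below the Margulis constant. A point $x\in X$ is \emph{thin} if $d(x,\gamma x)<\varepsilon_0$ for some $\gamma\neq1$. Only finitely many components of the thin set meet a given bounded set. Each component projects either to a relatively compact \emph{tube} in $X/\Gamma$, or to a \emph{cusp}, in which case its stabilizer is parabolic \cite[\S10]{BGS}.

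\section{The potential of a measure and its Hessian}

\subsection{The eigenvalue estimate}
Let $s>0$ and let $\mu$ be a nonzero positive measure on $X\cup S$ such that
\[
\varphi(x)=\int e^{-sb_p(x)}\,d\mu(p)
\]
is finite at one point, hence everywhere. We call $f=-\frac1s\log\varphi$ the \emph{$s$-potential} of $\mu$. At a point $x$, let $\mathbb E$ denote the mean for the probability measure $\varphi(x)^{-1}e^{-sb_p(x)}d\mu(p)$, and set
\[
v=\nabla b_p(x),\qquad A=\mathbb E\,\Pi(v),\qquad B=\mathbb E\,v\otimes v.
\]
Differentiating under the integral and using \eqref{hessb}, we get
\begin{equation}\label{hessf}
\nabla f=\mathbb E\,v,\qquad \Hess f=I+A-(s+2)B+s\,\nabla f\otimes\nabla f.
\end{equation}
So $f$ is $1$-Lipschitz. One more differentiation shows that $|\nabla^3f|$ is bounded by a constant depending only on $s$ and $X$.

\begin{prop}\label{eigen}
Let $f$ be an $s$-potential and $k=\lfloor\kappa(s)\rfloor$.

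{\rm(1)} At every point, at least $N-k$ eigenvalues of $\Hess f$ are greater than or equal to $\eta:=1-\kappa(s)/(k+1)>0$.

{\rm(2)} Suppose that $\Hess f(x)\leq0$ on a subspace of dimension $l\geq\kappa(s)$. Then $l=\kappa(s)$, and some $l$-dimensional subspace of $T_xX$ contains $\nabla b_p(x)$ for $\mu$-almost every $p$.
\end{prop}
\begin{proof}
Write $A=\sum_{i=1}^na_iP_{L_i}$ as in Lemma \ref{lines}(1). By Lemma \ref{lines}(2),
\[
a_i=\frac1m\tr(P_{L_i}A)=\mathbb E|P_{L_i}v|^2=\tr(P_{L_i}B).
\]
Thus $a_i\geq0$ and $\sum a_i\leq1$. The function $a/(1+a)$ is increasing and concave, so
\begin{equation}\label{key}
\tr\big((I+A)^{-1}B\big)=\sum_{i=1}^n\frac{a_i}{1+a_i}\leq\frac n{n+1}.
\end{equation}
Put $R=(I+A)^{1/2}\geq I$ and $T=(s+2)R^{-1}BR^{-1}$. Then $T\geq0$ and $\tr T\leq\kappa(s)$ by \eqref{key}, while \eqref{hessf} gives
\[
\Hess f\geq R(I-T)R.
\]
At most $k$ eigenvalues of $T$ exceed $\kappa(s)/(k+1)$. So $\Hess f\geq\eta R^2\geq\eta I$ on a subspace of codimension at most $k$, which proves (1).

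In case (2), $T$ has $l$ eigenvalues which are at least $1$, and $\tr T\leq\kappa(s)\leq l$. Hence $l=\kappa(s)$ and $T$ has rank $l$. So $B$ has rank $l$, and almost every $v$ lies in its image.
\end{proof}

\subsection{Pushing complexes to infinity}

\begin{prop}\label{push}
For each $s>0$ there are $r,c>0$ with the following property. Let $\Gamma\subset G$ be torsion-free and discrete, possibly trivial, and let $Y=X/\Gamma$. Let $f$ be a $\Gamma$-invariant $s$-potential, and $W$ a countable, locally finite simplicial complex with
\[
\dim W\leq N-1-\lfloor\kappa(s)\rfloor.
\]
Then every continuous map $\sigma_0:W\to Y$ extends to a homotopy $\sigma_t$, $t\in[0,\infty)$, whose tracks are piecewise geodesics of speed $r$, such that
\begin{equation}\label{gain}
f\circ\sigma_{i+1}\geq f\circ\sigma_i+c,\qquad i=0,1,2,\dots.
\end{equation}
\end{prop}
\begin{proof}
It suffices to construct the homotopy for $0\leq t\leq1$ and iterate. Let $k,\eta$ be as in Proposition \ref{eigen}. Choose $r$ with $r\sup|\nabla^3f|\leq\eta/16$ for all $s$-potentials. Let $\Theta$ be the positive part of $\Hess f-\frac\eta2I$, pulled back to $\sigma_0^*TY$. It is a continuous nonnegative symmetric operator of rank at least $N-k$.

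We claim that $\sigma_0^*TY$ has a continuous section $z$ with
\[
|z-\nabla f\circ\sigma_0|<\eta r/16,\qquad \Theta z\neq0\quad\text{everywhere}.
\]
Near any point there are continuous sections $e_1,\dots,e_{N-k}$ for which the $\Theta e_j$ are independent. The bundle map $z\mapsto(\langle\Theta z,e_j\rangle)_j$ is then onto $\mathbb R^{N-k}$ and has a continuous right inverse. A map from a compact polyhedron of dimension less than $N-k$ to $\mathbb R^{N-k}$ is a uniform limit of nowhere vanishing maps. So an arbitrarily small local change of $z$ makes $\Theta z\neq0$ on a given small compact subpolyhedron. Start with $z=\nabla f\circ\sigma_0$ and treat a cover by such subpolyhedra one at a time. Take the supports of the changes locally finite, their total size less than $\eta r/16$, and each change small enough to preserve the earlier ones. This proves the claim.

Put $u=\Theta z/|\Theta z|$. Since $u$ lies in the image of $\Theta$, we have $\Hess f(u,u)\geq\eta/2$. Since $\langle z,u\rangle\geq0$, we have $\langle\nabla f,u\rangle\geq-\eta r/16$. Define $\sigma_t=\exp_{\sigma_0}(tru)$. Taylor's formula gives
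\[
f\circ\sigma_1-f\circ\sigma_0\geq-\frac{\eta r^2}{16}+\frac{\eta r^2}4-\frac{\eta r^2}{16}=\frac{\eta r^2}8=:c.\qedhere
\]
\end{proof}

Because $f$ is $1$-Lipschitz, a lift $(y_t)$ of a track to $X$ satisfies
\begin{equation}\label{quasi}
c|i-j|\leq d(y_i,y_j)\leq r|i-j|.
\end{equation}
So the lifted tracks are quasi-geodesics with uniform constants.

\section{The Hausdorff dimension of compact subsets of the Heisenberg group}

\begin{prop}\label{avoid}
Let $E\subset S$ with $\dim_HE<s$, and let $W$ be a finite simplicial complex with $\dim W\leq N-1-\lfloor\kappa(s)\rfloor$. Then every continuous map $h:W\to S$ is a uniform limit of continuous maps $W\to S\setminus E$.
\end{prop}
\begin{proof}
Fix a large number $R$. There are balls $B(\xi_j,r_j)$, with $\sum r_j^s$ as small as we like, such that every point of $E$ lies in infinitely many of them. Let $p_j$ be the point on the ray $[o,\xi_j)$ at distance $\log(1/r_j)$ from $o$. Let $f$ be the $s$-potential with
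\[
\varphi=\cosh^{-s}d(\cdot,o)+\sum_j\cosh^{-s}d(\cdot,p_j).
\]
On the sphere of radius $R$ about $o$, the sum over $j$ is at most $2^se^{sR}\sum r_j^s$. Choose the balls so that this is at most $\cosh^{-s}R$. Then $f\geq R-C$ on this sphere, with $C$ independent of $R$. Also $f\leq d(o,\cdot)$ everywhere.

If $\xi\in B(\xi_j,r_j)$, the ray $[o,\xi)$ passes within a fixed distance of $p_j$, and $f(p_j)\leq0$. Therefore
\begin{equation}\label{block}
f\text{ does not tend to }+\infty\text{ along }[o,\xi)\text{ if }\xi\in E.
\end{equation}

Let $\sigma_0(w)$ be the point of $[o,h(w))$ at distance $R$ from $o$, and apply Proposition \ref{push}. By \eqref{gain},
\[
d(o,\sigma_i(w))\geq f(\sigma_i(w))\geq R-C+ci.
\]
Let $h_i:W\to S$ be the radial projection of $\sigma_i$, so that $h_0=h$. Since $d(\sigma_i,\sigma_{i+1})\leq r$, the maps $h_i$ and $h_{i+1}$ differ by at most $C'e^{-R-ci}$. So the $h_i$ converge uniformly to a continuous map $h_\infty$ within $C''e^{-R}$ of $h$. The constants do not depend on $R$.

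By \eqref{quasi}, the ray $[o,h_\infty(w))$ stays within bounded distance of the track of $w$. So $f\to+\infty$ along this ray, and $h_\infty(w)\notin E$ by \eqref{block}.
\end{proof}

\noindent{\it Proof of Theorem \ref{set}.}
Let $s>\dim_HE$ and $k=\lfloor\kappa(s)\rfloor$. Let $U\subset S$ be open and $j\leq N-1-k$. A class in $H_j(U,U\setminus E;\mathbb Z)$ is carried by a map of a finite simplicial pair of dimension $j$. A sufficiently close map is homotopic to it as a map of pairs, so the class is zero by Proposition \ref{avoid}. By Alexander duality, the \v Cech cohomology $H^i_c(E\cap U;\mathbb Z)$ vanishes for all $i\geq k$ and all $U$. Alexandroff's cohomological characterization of dimension \cite[Chapter VIII]{HW} gives $\dim E\leq k-1\leq\kappa(s)-1$. Now let $s$ decrease to $\dim_HE$. The statement for $\mathscr H$ follows because the Cayley transform is locally bi-Lipschitz.
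\qed

\section{The cohomological dimension of discrete subgroups}

\subsection{The Poincar\'e series and the thin part}
Let $\Gamma$ be torsion-free and discrete, let $s>\delta(\Gamma)$, and let $f$ be the $\Gamma$-invariant $s$-potential with
\begin{equation}\label{poincare}
\varphi=\sum_{\gamma\in\Gamma}\cosh^{-s}d(\cdot,\gamma o).
\end{equation}
In general $f$ is neither proper nor bounded below on $X/\Gamma$. The next lemma takes the place of these properties.

\begin{lem}\label{thin}
Given $c_0,C_0>0$, there is $t_0$ with the following property. Let $x_t$, $0\leq t\leq\ell$, be a unit speed geodesic with $x_0=o$ and
\begin{equation}\label{descend}
f(x_t)\leq f(x_u)-c_0(t-u)+C_0\qquad\text{for }0\leq u\leq t\leq\ell.
\end{equation}
Then $x_t$ is thin whenever $t_0\leq t\leq\ell$.
\end{lem}
\begin{proof}
Choose $a>1$ with $2^{-s-2}e^{s(a-1)}>e^{sC_0}$. Then choose $\theta>0$ such that two geodesics of length $a$ leaving a point at an angle at most $5\theta$ end within distance $1$ of each other. Suppose that $x=x_t$ is not thin and that $t$ is large. By \eqref{descend}, $\varphi(x)$ is large. The constants $C$ below depend neither on the geodesic nor on $t$.

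Put $\omega_\gamma=\cosh^{-s}d(x,\gamma o)$, and let $v_\gamma$ be the direction of $\gamma o$ seen from $x$ (any direction if $\gamma o=x$). We first show that
\begin{equation}\label{pairs}
\sum_{\angle(v_\beta,v_\gamma)\geq\theta}\omega_\beta\,\omega_\gamma\leq C.
\end{equation}
For a pair in this sum put $\alpha=\beta^{-1}\gamma$. Then $\omega_\beta\omega_\gamma\leq4^se^{-sd(o,\alpha o)}$. By \eqref{angle}, $\beta^{-1}x$ lies within $C_\theta$ of $[o,\alpha o]$. The orbit of $x$ is $\varepsilon_0$-separated, so a given $\alpha$ comes from at most $C(1+d(o,\alpha o))$ pairs. As $s>\delta(\Gamma)$, we get \eqref{pairs}.

Cover the unit sphere at $x$ by a bounded number of caps of radius $\theta$. One of them, with center $v_*$, carries weight at least $\varphi(x)/C$. Let $\Gamma_1$ be the set of $\gamma$ with $\angle(v_\gamma,v_*)\leq2\theta$. Split \eqref{poincare} as $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ is the sum over $\Gamma_1$. By \eqref{pairs},
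\begin{equation}\label{split}
\varphi(x)\varphi_2(x)\leq C,\qquad\text{and so}\qquad\varphi_1(x)\geq\varphi(x)/2.
\end{equation}

{\it Case 1: $\angle(v_*,-\dot x_t)\leq3\theta$.} The number of $\gamma$ with $d(x,\gamma o)<a$ is bounded. So the other elements of $\Gamma_1$ contribute at least $\varphi(x)/4$ to $\varphi(x)$. Each of them satisfies $d(x_{t-a},\gamma o)\leq d(x,\gamma o)-a+1$, by the choice of $\theta$. Hence
\[
\varphi(x_{t-a})\geq2^{-s-2}e^{s(a-1)}\varphi(x)>e^{sC_0}\varphi(x),
\]
which contradicts \eqref{descend}.

{\it Case 2: $\angle(v_*,-\dot x_t)>3\theta$.} For $\gamma\in\Gamma_1$ and $0\leq u\leq t$, \eqref{angle} gives
\begin{equation}\label{far}
d(x_u,\gamma o)\geq t-u+d(x,\gamma o)-C.
\end{equation}
In particular $d(o,\gamma o)\geq t-C$. So $\varphi_1(o)$ is bounded by a tail of the convergent series $\varphi(o)$, which tends to $0$ as $t\to\infty$. Define $u<t$ by $e^{s(t-u)}=\varphi(x)$. Since $\varphi(x)\leq2\varphi_1(x)\leq2e^{st}\varphi_1(o)$, we have $u\to+\infty$ as $t\to\infty$. On the other hand, \eqref{far} and \eqref{split} give
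\[
\varphi(x_u)\leq Ce^{-s(t-u)}\varphi_1(x)+e^{s(t-u)}\varphi_2(x)\leq C.
\]
By \eqref{descend}, this bounds $u$. So Case 2 is also impossible for large $t$.
\end{proof}

\noindent{\it Proof of Theorem \ref{group}{\rm(1)}.}
Choose $s>\delta(\Gamma)$ with $\kappa(s)<i$, and let $f$ be as above. The manifold $Y=X/\Gamma$ is oriented and aspherical, so we may assume $i\leq N$. Put $j=N-i$. Poincar\'e duality identifies $H^i(\Gamma;\mathcal V)$ with the locally finite homology $H_j^{\rm lf}(Y;\mathcal V)$.

Let $Y_0$ be the complement of the cusps. Triangulate $Y$ with simplices of diameter at most $1$, and let $Y_1$ be the union of the closed simplices which meet $Y_0$. Let $\alpha$ be a class vanishing on all parabolic subgroups. Each cusp lifts to the quotient of $X$ by a parabolic subgroup, so $\alpha$ vanishes on $Y\setminus Y_1$. By the exact sequence
\[
H_j^{\rm lf}(Y_1;\mathcal V)\to H_j^{\rm lf}(Y;\mathcal V)\to H_j^{\rm lf}(Y\setminus Y_1;\mathcal V),
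\]
the dual of $\alpha$ comes from the $j$-skeleton $W$ of $Y_1$. Since $j\leq N-1-\lfloor\kappa(s)\rfloor$, Proposition \ref{push} extends the inclusion of $W$ to a map $\sigma:W\times[0,\infty)\to Y$. The locally finite homology of $W\times[0,\infty)$ is zero. So it suffices to prove that $\sigma$ is proper.

The tracks have speed $r$ and $W$ is closed in $Y$. Hence it is enough to bound, for each compact $Z\subset Y$, the integers $T$ such that $\sigma_T(w)\in Z$ for some $w$. Lift such a track to $(y_t)$ in $X$, with $y_T$ at bounded distance from $o$. There is a point $y$ over $Y_0$ with $d(y,y_0)\leq1$. Let $x_t$, $0\leq t\leq\ell$, be the geodesic from $o$ to $y$. By \eqref{quasi}, $\ell\geq cT-C$, where constants may now depend on $Z$.

This geodesic satisfies \eqref{descend} with $c_0=c/r$ and some $C_0$. Indeed, for $u\leq t$, the points $x_u,x_t$ lie within a bounded distance of points $y_p,y_q$ with integer indices. If $q\leq p$, then $r(p-q)\geq t-u-C$, and \eqref{gain} gives \eqref{descend}. If $q>p$, then $y_q$ is within bounded distance of $[y_T,y_p]$. So $t\leq u+C$, and \eqref{descend} follows from the Lipschitz bound for $f$.

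By Lemma \ref{thin}, either $\ell\leq t_0$, or the segment $x_{[t_0,\ell]}$ lies in one component of the thin set. This component contains $y$, so it projects to a tube. It also meets the closed ball of radius $t_0$ about $o$, so only finitely many tubes can occur. On these tubes $f$ is bounded below, and \eqref{descend} bounds $\ell$. Thus $T$ is bounded.
\qed

\subsection{Convex cocompact subgroups and the case of equality}

\begin{prop}\label{handles}
Let $\Gamma$ be torsion-free, nonelementary and convex cocompact, with $\Omega(\Gamma)\neq\emptyset$. Let $l\geq\kappa(\delta(\Gamma))$ be an integer. Then at least one of the following holds:

{\rm(a)} $\overline Y=(X\cup\Omega(\Gamma))/\Gamma$ is built from handles of index at most $l-1$;

{\rm(b)} $l=\kappa(\delta(\Gamma))$, and $\Gamma$ preserves a totally geodesic subspace of dimension at most $l$.
\end{prop}
\begin{proof}
Let $\delta=\delta(\Gamma)$, and let $f$ be the $\delta$-potential of the Patterson--Sullivan measure $\mu$. By \eqref{poisson},
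\[
e^{-2f(z)}=(1-|z|^2)\Big(\int\Psi(z,\xi)^{-\delta/2}\,d\mu(\xi)\Big)^{2/\delta}
\]
is a smooth boundary defining function on $\overline Y$. (On $\Omega(\Gamma)$, the second factor is the conformal factor of the Nayatani type metric of \cite{SW2}.) Suppose that $\Hess f$ has at least $N-l+1$ positive eigenvalues everywhere. Then a $C^2$-small, compactly supported perturbation of $f$ is a Morse function with indices at most $l-1$, and (a) holds.

Otherwise Proposition \ref{eigen}(2) applies at some point $x$, and $l=\kappa(\delta)$. In the ball model centered at $x$, the set $\Lambda(\Gamma)={\rm supp}\,\mu$ lies in a great sphere $\Sigma$ of dimension $l-1$. The action of $G$ on $S$ is real algebraic. So the Zariski closure $\Lambda'\subset\Sigma$ of $\Lambda(\Gamma)$ has an algebraic stabilizer $H$, which contains $\Gamma$.

A nontrivial unipotent subgroup of $G$ has a unique fixed point in $S$. Since $\Gamma$ is nonelementary, the unipotent radical of $H$ is trivial. By Mostow's theorem \cite{Mo1}, the reductive group $H$ is stable under a Cartan involution. So its identity component $H^0$, which has finite index, has a totally geodesic orbit $X'\subset X$. The limit set of $H^0$ is $\partial X'$. It is $\Gamma$-invariant and contains $\Lambda(\Gamma)$, so $\Gamma$ preserves $X'$. A limit set lies in every closed invariant subset of $S$ with at least two points. Therefore $\partial X'\subset\Lambda'\subset\Sigma$ and $\dim X'\leq l$.
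\end{proof}

\noindent{\it Proof of Theorem \ref{group}{\rm(2)}.}
Suppose that $l=\cd\Gamma=\kappa(\delta(\Gamma))$. Since $\kappa(0)>1$, we have $l\geq2$, so $\Gamma$ is nonelementary. If $\Omega(\Gamma)=\emptyset$, then $\Gamma$ is cocompact on $X$. Otherwise alternative (a) is impossible, and $\Gamma$ preserves a totally geodesic $X'$ with $\dim X'\leq\cd\Gamma$. So $X'/\Gamma$ is a closed manifold of dimension $l$.

It remains to compare the totally geodesic subspaces of dimension at least $2$, which are classified in \cite{Wo}. A group acting cocompactly on one of them has critical exponent equal to its volume entropy. For $H^j_{\mathbb F'}$, with $j\leq n$ and $m'=\dim_{\mathbb R}\mathbb F'$, we have
\[
\cd\Gamma=m'j,\qquad\delta(\Gamma)+2=m'(j+1).
\]
So equality holds exactly when $j=n$. The other subspaces have constant curvature $-4$. For them $\delta(\Gamma)+2=2\cd\Gamma$, and \eqref{main} is strict.
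\qed

\begin{rem}
We do not claim that \eqref{main} is optimal in dimensions other than $n\dim_{\mathbb R}\mathbb F'$. We have treated the case of equality only for convex cocompact groups.
\end{rem}

\section{The topology of OC manifolds with nonnegative scalar curvature}

Let $M$ be a connected compact OC or spherical qc manifold modelled on $(G,S)$. Let $g$ be a metric in its conformal class whose scalar curvature $s_g$ is positive or identically zero. The Yamabe operator $L_g$ is a positive multiple of the nonnegative SubLaplacian, plus $s_g$. It satisfies
\begin{equation}\label{cov}
L_{\tilde g}u=\phi^{-\frac{Q+2}{Q-2}}L_g(\phi u),\qquad\tilde g=\phi^{\frac4{Q-2}}g
\end{equation}
(see \cite[Corollary 1.1]{SW2}, and \cite{SW1} for the qc case). The metric $g_S$ has constant scalar curvature $s_S>0$. The Green function $G_S$ of $L_S=L_{g_S}$ is bounded below by a positive constant, and $g_0$ is a constant multiple of $G_S(\infty,\cdot)^{4/(Q-2)}g_S$ (cf. \cite{ACD}). For the maximum principle, Harnack's inequality and interior estimates for these operators, see \cite{Bo}.

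\subsection{The developing map}
Let $\dev:\widetilde M\to S$ be the developing map and $\rho$ the holonomy. To apply Theorem \ref{group}, we need the following auxiliary fact. See \cite{SY} for the locally conformally flat case and \cite{CCY} for the CR case. As in those papers, we compare two Green functions.

\begin{lem}\label{inj}
The developing map is injective.
\end{lem}
\begin{proof}
If $\widetilde M$ is compact, $\dev$ is a covering of $S$ and so a diffeomorphism. Assume it is not compact. Fix $x\in\widetilde M$, normalize so that $\dev(x)=\infty$, and let $F=\dev^{-1}(\infty)$, a discrete set. Write $\dev^*g_0=U^{4/(Q-2)}g$ off $F$. By \eqref{cov}, $L_gU$ is a positive combination of Dirac masses at the points of $F$. After a dilation, the mass at $x$ is $1$.

Exhausting $\widetilde M$, we obtain the minimal Green function $u$ with pole $x$, and $0<u\leq U$. Minimality means that $w\geq u$ whenever $w\geq0$ and $L_gw\geq\delta_x$. The difference $U-u$ is smooth near $x$.

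The central vector field $Z=\partial/\partial t_1$ of $\mathscr H$ extends smoothly to $S$. Pull it back to $\widetilde M$. It preserves the flat volume $U^{2Q/(Q-2)}dV_g$, so
\[
h:=Zu+\frac{Q-2}{2Q}({\rm div}_gZ)\,u=U\cdot Z(u/U)\qquad\text{off }F.
\]
The first expression is smooth off $x$. It is unchanged if $u$ is replaced by $u-U$, so $h$ extends smoothly to $x$. Since $Z$ commutes with the flat SubLaplacian, \eqref{cov} gives $L_gh=0$ on $\widetilde M$.

Let $D\subset\widetilde M$ be a compact domain whose translates cover $\widetilde M$. For $\gamma\in\pi_1(M)$ write $\rho(\gamma)=\tau\circ D_\lambda\circ k$. Then
\[
\rho(\gamma)^*g_0=\lambda^2k^*g_0,\qquad\rho(\gamma)^*Z=\lambda^{-2}k^*Z.
\]
Since $K$ is compact, the first identity gives $\inf_{\gamma D}U\leq C\lambda^{(Q-2)/2}$. For all but finitely many $\gamma$, Harnack's inequality and interior estimates give $\|u\circ\gamma\|_{C^1(D)}\leq C\inf_{\gamma D}u$. So on $\gamma D$ we have $u\leq C\lambda^{(Q-2)/2}$ and, by the second identity, $|h|\leq C\lambda^{-2}u$. On the remaining compact set $h$ is bounded and $u$ is bounded below. Hence
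\[
|h|\leq Cu^{\frac{Q-6}{Q-2}}\qquad\text{on }\widetilde M.
\]

As $Q>6$, for each $\varepsilon>0$ there is $C_\varepsilon>0$ with $|h|\leq\varepsilon+C_\varepsilon u$. The functions $w=C_\varepsilon u+\varepsilon\pm h$ are nonnegative, and $L_gw\geq C_\varepsilon\delta_x$ because $s_g\geq0$. Minimality gives $|h|\leq\varepsilon$. Thus $h=0$.

A neighborhood of $x$ is identified with the exterior of a large ball in $\mathscr H$. There $u/U$ is constant along the $t_1$-direction and tends to $1$ at infinity. So $u=U$ near $x$, and then on all of $\widetilde M\setminus F$ by Harnack's inequality. Since $u$ has no pole other than $x$, we get $F=\{x\}$.
\end{proof}

\subsection{The holonomy group}
We can now write $M=\Omega/\Gamma$, where $\Gamma\cong\pi_1(M)$ is discrete and $\Omega\subset\Omega(\Gamma)$ is simply connected. The homological argument for convex cocompactness below is in the spirit of Izeki \cite{Iz}.

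\begin{prop}\label{cc}
We have $\Omega=\Omega(\Gamma)$. Either $\Omega=\mathscr H$ and $M$ is scalar vanishing, or $\Gamma$ is convex cocompact with $\delta(\Gamma)\leq\frac{Q-2}2$. If $M$ is scalar positive, then $\delta(\Gamma)<\frac{Q-2}2$.
\end{prop}
\begin{proof}
Put $s=(Q-2)/2$ and write $g=w^{4/(Q-2)}g_S$ on $\Omega$. Then $w\circ\gamma=|\gamma'|^{-s}w$, so $w\to+\infty$ at $\partial\Omega$. Set $w=+\infty$ on $S\setminus\Omega$. For $T>0$, the function $w_T=\min(w,T)$ is a supersolution of $L_S$ on $S$. So it is the $G_S$-potential of the positive measure $L_Sw_T$, whose mass is $s_S\int w_T$. Evaluating at one point of $\Omega$ bounds this mass independently of $T$.

Hence $w\in L^1(S)$, and $\nu=L_Sw$ is a nonzero finite positive measure. By \eqref{cov}, $\nu$ is conformal of dimension $s$. Also $\Omega$ is dense in $S$. Since $\Omega/\Gamma$ is compact, it follows that $\Omega=\Omega(\Gamma)$.

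If $\Gamma$ is elementary, then either it is convex cocompact with $\delta(\Gamma)=0$, or it is parabolic. In the latter case $\Omega=\mathscr H$ and the flat metric descends to $M$, so $M$ is scalar vanishing.

Let $\Gamma$ be nonelementary. Then $\delta(\Gamma)\leq s$, so $\kappa(\delta(\Gamma))\leq N/2$. By Selberg's lemma we may assume that $\Gamma$ is torsion-free. A parabolic subgroup with nonzero $H^{N-1}(\,\cdot\,;\mathbb Z/2)$ is cocompact on a horosphere and has critical exponent $Q/2>s$. So $\Gamma$ has no such subgroup, and Theorem \ref{group}(1) gives $H^{N-1}(\Gamma;\mathbb Z/2)=0$. Thus the compact boundary $M$ of $\overline Y=(X\cup\Omega)/\Gamma$ is null-homologous mod $2$. Then $H_N(\overline Y,M;\mathbb Z/2)\neq0$, so $\overline Y$ is compact and $\Gamma$ is convex cocompact.

If $s_g>0$, then $\nu$ has positive density on $\Omega$. Summing $\nu$ over the translates of a small ball gives $\sum_\gamma e^{-sd(o,\gamma o)}<\infty$. The Poincar\'e series diverges at $\delta(\Gamma)$, so $\delta(\Gamma)<s$.
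\end{proof}

\subsection{Homotopy groups and diffeomorphism types}\mbox{}

\noindent{\it Proof of Theorem \ref{top}.}
If $\Omega=\mathscr H$, then $M$ is aspherical and scalar vanishing. Otherwise $\Gamma$ is convex cocompact, hence word hyperbolic. Let $\Gamma_0$ be a torsion-free subgroup of finite index. By Theorem \ref{group} and Proposition \ref{cc},
\[
\cd\Gamma_0\leq\kappa(\delta(\Gamma))\leq N/2,
\]
and the second inequality is strict if $M$ is scalar positive.

Suppose $\cd\Gamma_0\leq N/2-1$. The theorem of Bestvina and Mess \cite{BM} gives $\dim\Lambda(\Gamma)=\cd\Gamma_0-1\leq N/2-2$. By Alexander duality in $S^{N-1}$, $\widetilde H_i(\Omega;\mathbb Z)=0$ for $i\leq N/2-1$. Since $\Omega$ is simply connected, the Hurewicz theorem gives $\pi_i(M)=0$ for $2\leq i\leq N/2-1$.

Suppose $\cd\Gamma_0=N/2$. By Theorem \ref{group}(2), $\Gamma_0$ acts cocompactly on $H^n_{\mathbb F'}$ with $\dim_{\mathbb R}\mathbb F'=m/2$. So does $\Gamma$, as it has the same limit set. This is the exceptional case. For any such group, $\Omega(\Gamma)$ is the complement of a great sphere of dimension $N/2-1$, so it is homotopy equivalent to $S^{N/2-1}$. The Patterson--Sullivan measure $\mu$ has dimension $(Q-2)/2$. By \eqref{cov}, the metric $\big(\int G_S(\cdot,\xi)\,d\mu(\xi)\big)^{4/(Q-2)}g_S$ is $\Gamma$-invariant and has zero scalar curvature.
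\qed

\medskip
\noindent{\it Proof of Theorem \ref{diff}.}
By Proposition \ref{cc}, $M$ is the boundary of the compact aspherical manifold $\overline Y=(X\cup\Omega)/\Gamma$, where $\Gamma\cong\pi$ and $\delta(\Gamma)<10$. If $\Gamma$ is elementary, $\overline Y$ is $D^{16}$ or $S^1\times D^{15}$. Otherwise Proposition \ref{handles} with $l=8$ shows that $\overline Y$ is built from handles of index at most $7$.

The structure group of $T\overline Y$ is ${\rm Spin}(9)$, so $\overline Y$ is spin. Let $q=\frac12p_1(T\overline Y)\in H^4(\pi;\mathbb Z)$ be its spin characteristic class. The real class $p_1$ is represented by an ${\rm F}_{4(-20)}$-invariant $4$-form. Such forms vanish, because the compact dual $\mathbb OP^2$ has no cohomology in degree $4$. So $q$ is torsion. Since $\pi_i(B{\rm Spin})=0$ for $i\leq7$, $i\neq4$, the class $q$ determines a stable spin bundle over a $7$-complex.

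Let $\overline Y$ and $\overline Y'$ give the same pair $(\pi,q)$. Then there is a homotopy equivalence between them which preserves the stable tangent bundle. It is simple, because the Whitehead group of a torsion-free hyperbolic group vanishes \cite{BLR}. So both manifolds are $16$-dimensional thickenings of one finite complex of dimension at most $7$. By Wall's theorem \cite[\S5]{Wa}, thickenings of a $k$-complex in dimension at least $\max(2k+1,6)$ are classified by their stable tangent bundles. Hence $\overline Y$ and $\overline Y'$ are diffeomorphic, and so are their boundaries. Finally, $H^4(\pi;\mathbb Z)$ is finitely generated, so its torsion subgroup is finite.
\qed

\end{document}
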